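\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathbb O}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Y}{\mathcal Y}
\newcommand{\YC}{\mathcal Y_{\mathfrak C}}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\Avg}{Avg}

\begin{document}

\title[Tamagawa numbers of Kac--Moody groups]{The Tamagawa number of a Kac--Moody group\\ over a function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Eisenstein series attached to the thick flag variety of a symmetrizable Kac--Moody group over a function field. Under mild conditions on the field of constants, we prove that the residue of the Borel series at the Weyl vector is a constant function, and we evaluate it. This gives a Tamagawa number formula in affine and indefinite type. An equidistribution theorem takes the place of spectral theory. We also prove a functional equation, modulo cusp forms, between the cuspidal series of two opposite maximal parabolic subgroups. Arbitrary unramified automorphic $L$-functions occur in it.
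\end{abstract}

\maketitle

\section{Introduction}

Langlands drew two arithmetic conclusions from the constant terms of Eisenstein series. From the residue of the Borel series at the Weyl vector he computed the Tamagawa number of a Chevalley group \cite{La1}, and in the cuspidal series he found automorphic $L$-functions \cite{La2}. Harder \cite{Ha} carried the first computation over to function fields. The same residue governs the number of rational points of given height on a flag variety \cite{FMT,Pe}. Both conclusions come from the term indexed by the longest element of the Weyl group.

The study of Eisenstein series on Kac--Moody groups was begun, in the affine case, by Garland \cite{G} over $\mathbb Q$ and by Kapranov \cite{Kap} over function fields; see also \cite{Liu,LL}. In indefinite type, convergence was studied by Carbone--Garland--Lee--Liu--Miller \cite{CGLLM}, and Lee--Liu--Oliver \cite{LLO} proved it at every point of the Tits cone over a function field. Many cuspidal series are known to be entire \cite{GMP,CLL}. These series are sums over the thin flag variety. Since an infinite Weyl group has no longest element, their constant terms yield neither a volume nor new $L$-functions (cf.\ \cite{Sh}).

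Braverman and Kazhdan \cite{BK} proposed to recover the missing term from the opposite parabolic subgroups. For untwisted affine groups over function fields they announced a Tamagawa number formula, modelled on Langlands' computation, and a relation between Eisenstein series and infinite products of $L$-functions. To our knowledge the proofs have not appeared, and nothing was known in indefinite type. The local ingredient is the Gindikin--Karpelevich formula, which is available from \cite{BFK,BGKP} in affine type and from \cite{He,BGR,MPW} in general. It only controls an average over the unipotent group. In finite dimensions, the spectral theory of automorphic forms shows that the residue equals its average, and that argument is not available here.

In this paper we treat both problems in affine and indefinite type. Let $F$ be the function field of a smooth projective geometrically connected curve $X$ of genus $g$ over $\Fq$, of characteristic $p$. Let $G$ be the complete simply connected Kac--Moody group of an indecomposable symmetrizable $n\times n$ generalized Cartan matrix $A=(a_{ij})$ which is not of finite type. Let $W(t)=\sum_{w\in W}t^{\ell(w)}$ be the Poincar\'e series of its Weyl group, and let $1/\omega$ be the radius of convergence of $W(t)$.

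We write $\Y$ for the adelic space $G_{\A}/\mathbb K$. The Iwasawa decompositions for the Borel subgroup $B$ and for its opposite $B^-$ attach coweights $\mu(y)$ and $\nu(y)$ to a point $y\in\Y$, the second of which may be infinite. Let $\YC$ be the set of $y$ for which $\mu(y)$ lies in the open Tits cone $\mathfrak C$. The thick flag variety $B^-(F)\backslash G(F)$ is a union of cells $\B_w$ of codimension $\ell(w)$. For $y\in \YC$, let $N_{\nu,w}(y)$ be the number of $z\in\B_w$ of height $\nu(zy)=\nu$. These points form finitely many orbits under an infinite group of automorphisms of $y$, and each orbit is counted with the size prescribed by the Riemann--Roch theorem (Definition~\ref{def-E}). Put
\[
\kappa=\frac{\#\mathrm{Pic}^0(X)}{q^{g-1}(q-1)},\qquad
\mathfrak r=\kappa^n\prod_v(1-q_v^{-1})^n\,W(q_v^{-1}),
\]
where $v$ runs over the places of $F$ and $q_v=q^{\deg v}$. For $\beta$ in the coroot lattice $Q^\vee$, we write $\beta\to\infty$ if all its coordinates in the basis of simple coroots tend to $+\infty$. Our main result is the following.

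\begin{theorem}\label{main}
Assume that $q>\omega$ and $p>\max_{i\ne j}|a_{ij}|$. Let $y\in\YC$, let $\Omega\subset W$ be a finite set containing $1$, and put $N_\nu(y)=\sum_{w\in\Omega}N_{\nu,w}(y)$.
\begin{enumerate}
\item We have $q^{-\la2\rho,\nu\ra}N_\nu(y)\to\mathfrak r$ as $\nu-\mu(y)\to\infty$ in $Q^\vee$.
\item The series $E_\lambda(y)=\sum_\nu N_\nu(y)q^{-\la\lambda+\rho,\nu\ra}$ converges absolutely if $\mathrm{Re}\la\lambda,\alpha_i^\vee\ra>1$ for all $i$. As $\lambda\to\rho$ through real points of this range,
\[
\prod_{i=1}^n\bigl(1-q^{1-\la\lambda,\alpha_i^\vee\ra}\bigr)\,E_\lambda(y)\longrightarrow\mathfrak r .
\]
\item If $A$ is affine, then the full sum $\sum_{w\in W}N_{\nu,w}$ is finite and automorphic. It satisfies \textup{(1)} along $\nu=\nu_0+k\xi$, $k\to\infty$, where $\nu_0\in\mu(y)+Q^\vee$ is arbitrary and $\xi$ is the primitive positive imaginary coroot.
\end{enumerate}
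\end{theorem}

Part (1) is the Manin--Peyre asymptotic formula for the thick flag variety. This variety is not quasi-compact, and $\Omega$ plays the role of the open subset in Manin's conjecture. Some condition like $q>\omega$ is needed for $\mathfrak r$ to make sense. One has $\omega\le n-1$ always, $\omega=1$ in affine type, and $\omega=1.13\ldots$ for $E_{10}$ \cite{Te}. The condition on $p$ is empty in simply laced type. Thus the theorem applies to $E_9$ and $E_{10}$ over every function field.

For a finite-dimensional simply connected group, Langlands' argument shows that
\[
q^{(1-g)\dim G}\sum_{\mathcal F\in\mathrm{Bun}_G(\Fq)}\frac1{\#\mathrm{Aut}\,\mathcal F}
\]
equals $\kappa^n$ divided by the residue in (2). Following \cite{BK}, we take this quotient as the definition of the volume $\mathrm{vol}(G)$ in infinite dimensions, where there is no Haar measure. Theorem~\ref{main} says that it does not depend on $y$, and that
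\begin{equation}\label{weil}
\mathrm{vol}(G)\cdot\prod_v(1-q_v^{-1})^n\,W(q_v^{-1})=1 .
\end{equation}
In finite dimensions the factor at $v$ is $q_v^{-\dim G}\#G(\mathbb F_{q_v})$, so \eqref{weil} is the statement that the Tamagawa number is one. For the untwisted affinization of a simple group with degrees $2=d_1\le\dots\le d_r$, Bott's formula for $W(t)$ gives
\[
\mathrm{vol}(G)=\prod_{i=1}^r\zeta_X(d_i)\Big/\prod_{i=2}^r\zeta_X(d_i-1);
\]
this is the case considered in \cite{BK}. In indefinite type the local factor need not be a ratio of cyclotomic polynomials. For example, $W(t)=(1+t)^2(1+t+t^2)/(1-t^2-t^3)$ when $W=PGL_2(\mathbb Z)$.

Our second result needs no condition on $p$ or $q$. Let $P=MN$ be a maximal parabolic subgroup with $M$ finite-dimensional, let $U_M$ be a maximal unipotent subgroup of $M$, and let $Z$ be the central torus of $G$. Let $r_j$ be the representation of the dual group $M^\vee$ on the $j$-th graded piece of the dual nilradical. Given an unramified cuspidal Hecke eigenform $f$ on $M$ with unitary central character, we form Eisenstein series $E^+(f,s)$ and $E^-(f,s)$ for $P$ and for its opposite. The second is summed cell by cell.

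\begin{theorem}\label{fe}
For $\mathrm{Re}(s)$ large, $E^-(f,s)$ is an automorphic function on $\YC$, and
\[
E^-(f,s)=q^{(g-1)\dim U_M}\prod_{j\ge1}\prod_{k\ge0}L(js+k,f,r_{j,k})\cdot E^+(f,s)+\varphi_s ,
\]
where $\varphi_s$ is a cusp form and the product is expanded as a power series in $q^{-s}$. The $r_{j,k}$ are virtual representations of $M^\vee$ depending only on $G$ and $P$. For each $j$ almost all of them vanish, and $r_{j,0}=r_j$. All cusp forms vanish outside a fixed finite set of $G(F)Z(\A)$-orbits.
\end{theorem}

Essentially every irreducible representation of a dual group occurs as $r_1$ for some $G$. We also show that the term $\varphi_s$ cannot be omitted in general when $g\ge2$ (Proposition~\ref{examples}). The theorem does not by itself give the analytic continuation of these $L$-functions.

The main step towards Theorem~\ref{main} is to show that points of large height equidistribute in the compact quotient $U(F)\backslash U(\A)$ of the pro-unipotent radical $U$ of $B$. The relevant Weyl sums are not Euler products. In the spirit of Daboussi and K\'atai \cite{Kat}, we fix a point away from a few places and average over these places only. The phase is then a polynomial over $\Fq$ whose leading part does not depend on the point that was fixed. We identify its multilinear part with an iterated Lie bracket and apply Weyl differencing, as in \cite{GW}.

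The paper is organized as follows. Section~\ref{prelim} recalls the groups and the local formulas. In Section~\ref{eis} we define the series and determine the asymptotics of their constant terms (Proposition~\ref{count}). In Section~\ref{equi} we prove the bound for Weyl sums (Lemma~\ref{weyl}) and deduce Theorem~\ref{main}. Section~\ref{cusp} contains the proof of Theorem~\ref{fe}.

\section{Preliminaries}\label{prelim}

In this section we set up the adelic space and collect the local results that we use.

Let $I=\{1,\dots,n\}$. Fix a split torus $H$ with cocharacter lattice $X_*$, linearly independent simple roots $\alpha_i$, and simple coroots $\alpha_i^\vee$ forming part of a basis of $X_*$. Let $Q^\vee_+$ be the monoid generated by the $\alpha_i^\vee$, and write $\mu\le\mu'$ if $\mu'-\mu\in Q_+^\vee$. Fix $\rho$ with $\la\rho,\alpha_i^\vee\ra=1$ for all $i$, and put $|\beta|=\la\rho,\beta\ra$. Let $\Phi_\pm$ be the sets of positive and negative roots, $m_\alpha$ the root multiplicities, and $s_i$ the simple reflections. The set $\Phi_w=\Phi_+\cap w^{-1}\Phi_-$ has $\ell(w)$ elements, with sum $\rho-w^{-1}\rho$.

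The interior $\mathfrak C\subset X_*\otimes\mathbb R$ of the Tits cone is convex. If $\mu\in\mathfrak C\cap X_*$, then $\mu$ has finite stabilizer in $W$, its dominant conjugate $\mu^+$ satisfies $w\mu\le\mu^+$ for all $w$, and $\la\alpha,\mu\ra\to\infty$ as $\alpha$ runs over $\Phi_+$ (see \cite[\S3.12]{Kac}).

Let $G^0$ be Tits' minimal group, with root subgroups $x_i:\mathbb G_a\to G^0$ and negative Borel subgroup $B^-=HU^-$. Let $G\supset G^0$ be Mathieu's positive completion, with Borel subgroup $B=HU$ and minimal parabolic subgroups $P_i$. We use the following facts from \cite[\S\S3--5]{Ro}; see also \cite[Chapter 8]{Ma1}.

\begin{itemize}
\item[(G1)] The group $U$ is a pro-unipotent group scheme over $\mathbb Z$. Let $\mathfrak n=\bigoplus_{\alpha>0}\mathfrak g_\alpha$ be the integral form of the positive nilpotent subalgebra, with Chevalley generators $e_i$. A homogeneous basis $\{e\}$ of $\mathfrak n$ gives coordinates $u_e$ on $U$, and
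\[
(uu')_e=u_e+u'_e+p_e(u,u').
\]
Here $p_e$ is an integral polynomial in the coordinates of smaller height. It is homogeneous of weight $\mathrm{ht}(e)$ when each coordinate is weighted by its height, so it has no linear terms.
\item[(G2)] A closed set $\Psi\subset\Phi_+$ defines a subgroup $U_\Psi$. It is normal in $B$ if $\Psi$ is an ideal of $\Phi_+$, and normal in $P_i$ if moreover $s_i\Psi=\Psi$. With $U_w=U_{\Phi_w}$ and $U^w=U_{\Phi_+\setminus\Phi_w}$, we have unique factorizations $U=U_wU^w=U^wU_w$.
\item[(G3)] Over a field, $G=\bigsqcup_wBwB=\bigsqcup_wB^-wU$ and $U\cap B^-=1$. The set $B^-wU\cup B^-ws_iU$ is stable under right multiplication by $P_i$.
\item[(G4)] Let $K_v\subset G(F_v)$ be generated by the groups $P_i(\mathcal O_v)$. Then $G(F_v)=B(F_v)K_v$ and $B(F_v)\cap K_v=B(\mathcal O_v)$. The group $K_v\cap G^0(F_v)$ is the stabilizer of the origin of the masure, and $G^0(F_v)K_v$ is the disjoint union of the sets $U^-(F_v)hK_v$ with $h\in H(F_v)/H(\mathcal O_v)$.
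\end{itemize}
The hypothesis on $p$ enters only through the next fact (\cite[6.11]{Ro}, \cite[Proposition D and \S7]{Ma2}).
\begin{itemize}
\item[(G5)] If $p>\max_{i\ne j}|a_{ij}|$, then the Lie algebra $\mathfrak n\otimes\mathbb F_p$ is generated by the $e_i$.
\end{itemize}

For a point $y$ of $U^-(F_v)hK_v/K_v$, define $\nu_v(y)\in X_*$ by $|\chi(h)|_v=q_v^{\la\chi,\nu_v(y)\ra}$ for all characters $\chi$ of $H$. Let $Z_{v,\beta}$ be the set of $y\in U(F_v)K_v/K_v$ for which $\nu_v(y)$ is defined and equal to $\beta$. For $\beta=\sum\beta_i\alpha_i^\vee$ write $x^\beta=\prod x_i^{\beta_i}$, and put
\[
D(x,t)=\sum_{w\in W}\prod_{\alpha\in\Phi_w}\frac{t-x^{\alpha^\vee}}{1-tx^{\alpha^\vee}},\qquad \G(x,t)=\frac{W(t)}{D(x,t)} .
\]
By \cite[\S3]{MPW},
\begin{equation}\label{corr}
\G=\mathfrak m\Delta,\qquad \Delta=\prod_{\alpha\in\Phi_+\text{ real}}\frac{1-tx^{\alpha^\vee}}{1-x^{\alpha^\vee}},
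\end{equation}
where $\mathfrak m\in\mathbb Z[t][[x]]$ is $W$-invariant with constant term $1$. In particular
$\G=1+(1-t)\sum_ix_i+\cdots$. The Gindikin--Karpelevich formula reads as follows.

\begin{proposition}[\cite{He,BGR}]\label{GK}
The set $Z_{v,\beta}$ is finite, it is empty unless $\beta\in Q_+^\vee$, and
\[
\sum_\beta\#Z_{v,\beta}\;q_v^{-|\beta|}x^\beta=\G(x,q_v^{-1}).
\]
\end{proposition}

\begin{proof}
The first two assertions are in \cite{He}. For a regular dominant coweight $\lambda$, \cite[Theorem 7.3]{BGR} states that the Satake transform of the double coset of $\lambda$ is $q_v^{\la\rho,\lambda\ra}\mathfrak m\sum_ww(\Delta e^\lambda)$, with $t=q_v^{-1}$ and $x^\beta=e^{-\beta}$. By the approximation theorems of \cite{He}, the coefficient of $e^{\lambda-\beta}$ in this transform is $q_v^{\la\rho,\lambda-\beta\ra}\#Z_{v,\beta}$ once $\lambda$ is sufficiently dominant. For such $\lambda$, only $w=1$ contributes to that coefficient.
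\end{proof}

Thus $Z_{v,0}$ is a point. Let $\mathfrak p_v$ be the maximal ideal of $\mathcal O_v$. A computation in $SL_2$ exhibits $q_v-1$ points of $Z_{v,\alpha_i^\vee}$, and the proposition shows that there are no others:
\begin{equation}\label{simple}
Z_{v,\alpha_i^\vee}=\{x_i(a)K_v:\ 0\ne a\in\mathfrak p_v^{-1}/\mathcal O_v\}.
\end{equation}

\begin{lemma}\label{local}
\begin{enumerate}
\item The series $\G$ converges near $(x,t)=0$, and there $\G\prod_i(1-x_i)=1+O(\|(x,t)\|^2)$. Moreover $\#Z_{v,\beta}\le(Cq_v)^{|\beta|}$, with $C$ depending only on $A$.
\item Let $t=q_v^{-1}<1/\omega$. Then $\G(\cdot,t)$ converges on a polydisc of radius greater than $t$, and $\G((t,\dots,t),t)=W(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|x_i|\le r<1$ and $|t|\le t_0<t_1<1/\omega$. The factors in $D$ are bounded, and all but finitely many roots give a factor of modulus at most $t_1$. So the term indexed by $w$ is $O(t_1^{\ell(w)})$, and $D$ is holomorphic for $|x_i|<1$, $|t|<1/\omega$. As $D(0,0)=1$, the first assertions of (1) follow.

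Let $\G_\beta\in\mathbb Z[t]$ be the coefficient of $x^\beta$. Since $q_v^{|\beta|}\G_\beta(q_v^{-1})$ is an integer for every $v$, we have $\deg\G_\beta\le|\beta|$. Cauchy's estimates at the origin now give $|\G_\beta(t)|\le C^{|\beta|}$ for $|t|\le1$.

For (2), set $x=(r,\dots,r)$. The resulting series in $r$ has nonnegative coefficients and equals $W(t)/D$ near $r=0$. For $0\le r\le t$ all terms of $D$ are nonnegative, so $D\ge1$. By Pringsheim's theorem the radius of convergence exceeds $t$. At $r=t$ every term with $w\ne1$ vanishes, because $\Phi_w$ contains a simple root. Hence $D=1$ there.
\end{proof}

Let $\A$ be the ad\`ele ring and $\OO=\prod_v\mathcal O_v$. The group $U(\A)$ is the projective limit of the adelic points of the finite-dimensional quotients of $U$. Define
\[
\Y=B(\A)/B(\OO)\ \subset\ \prod_vG(F_v)/K_v .
\]
We write elements of adelic groups for their images in $\Y$. The set $\Y$ is stable under each $P_i(\A)=B(\A)P_i(\OO)$, and hence under all of $G(F)$. For $y\in U(\A)h$ with $h\in H(\A)$, define $\mu(y)\in X_*$ by $|\chi(h)|=q^{\la\chi,\mu(y)\ra}$. A function $\varphi$ on $\YC=\mu^{-1}(\mathfrak C)$ is \emph{automorphic} if $\varphi(\gamma y)=\varphi(y)$ whenever $\gamma\in G(F)$ and $y,\gamma y\in\YC$.

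Let $\Y^0\subset\Y$ be the restricted product of the sets $G^0(F_v)K_v/K_v$. Put $\nu(y)=\sum_v\deg(v)\nu_v(y_v)$ on $\Y^0$, and $\nu(y)=\infty$ elsewhere. The function $\nu$ is invariant under $B^-(F)$.

For a split unipotent or pro-unipotent group $V$, we give $[V]=V(F)\backslash V(\A)$ its invariant probability measure. When $V$ is finite-dimensional, this also normalizes the Haar measure on $V(\A)$. For example, $\alpha(h)\OO\subset\A$ has volume $q^{\la\alpha,\mu(h)\ra+1-g}$.

\begin{lemma}\label{adapted}
Let $\Psi$ be an ideal of $\Phi_+$ and $y\in\Y$. If $\la\alpha,\mu(y)\ra>2g-2$ for all $\alpha\in\Psi$, then $U_\Psi(\A)y=U_\Psi(F)y$.
\end{lemma}

\begin{proof}
Write $y=uh$ and filter $U_\Psi$ by height. The graded pieces are sums of the vector groups $\mathfrak g_\alpha$, on which $U$ acts trivially. The stabilizer of $y$ therefore has graded pieces $\mathfrak g_\alpha\otimes\alpha(h)\OO$. By Riemann--Roch, $\A=F+\alpha(h)\OO$. Successive approximation writes any element of $U_\Psi(\A)$ as a rational element times an element of the stabilizer.
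\end{proof}

\begin{lemma}\label{measure}
Let $h\in H(\A)$ and $\mu=\mu(h)$. Let $c_w(h)=q^{\la\rho,\mu-w\mu\ra+(1-g)\ell(w)}$ be the volume of $hU_w(\OO)h^{-1}$. For every function $\phi\ge0$ on the orbit $U(\A)h\subset\Y$,
\[
\sum_{y\in U(\A)h}\phi(y)=c_w(h)^{-1}\sum_{y\in U^w(\A)h}\int_{U_w(\A)}\phi(uy)\,du .
\]
\end{lemma}

\begin{proof}
The action of $U$ on $U/U^w\cong U_w$ factors through a finite-dimensional unipotent group, so it preserves the Haar measure of $U_w(\A)$. Let $\phi$ be the characteristic function of the point $u_0h$. The sum on the right is then the measure of the image of $u_0hU(\OO)h^{-1}$ in $U(\A)/U^w(\A)$, which is $c_w(h)$.
\end{proof}

\section{Eisenstein series for the thick flag variety}\label{eis}

In this section we define the series, prove their invariance, and estimate their constant terms.

By (G3), $B^-(F)\backslash G(F)$ is the disjoint union of the cells
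\[
\B_w=B^-(F)\backslash B^-(F)wU(F)\cong U_w(F)\backslash U(F).
\]
A \emph{level} is a subgroup $R=U_\Psi$, where $\Psi$ is an ideal with finite complement in $\Phi_+$. We put
\[
\delta_R(y)=q^{\la2\rho,\mu(y)\ra-\sum_{\alpha\in\Phi_+\setminus\Psi}m_\alpha(\la\alpha,\mu(y)\ra+1-g)} .
\]
We say that $R$ is \emph{adapted} to $y$ if the hypothesis of Lemma~\ref{adapted} holds. For $y\in\YC$, every sufficiently small level is adapted.

\begin{definition}\label{def-E}
Let $\phi$ be a $B^-(F)$-invariant function on $\Y$. For a level $R$ and $y\in\Y$, set
\[
E_w(\phi,R,y)=\delta_R(y)\sum_{(z,y')}\frac{\phi(zy')}{\#\mathrm{Stab}(z,y')} .
\]
The sum is over the orbits of $R(F)$ on $\B_w\times R(\A)y$, for the action $\gamma(z,y')=(z\gamma^{-1},\gamma y')$. For $y\in\YC$, set $E_w(\phi,y)=E_w(\phi,R,y)$ with $R$ adapted to $y$. Finally, $N_{\nu,w}(y)=E_w(\phi_\nu,y)$, where $\phi_\nu$ is the characteristic function of $\{y:\nu(y)=\nu\}$.
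\end{definition}

The stabilizers are finite, since $U_w(F)$ is discrete in $U_w(\A)$. For $\phi\ge0$ the sum lies in $[0,\infty]$, and for complex $\phi$ we require absolute convergence. The function $E_w(\phi,R,\cdot)$ is invariant under $B(F)R(\A)$.

If $R$ is adapted to $y$, then $E_w(\phi,R,y)$ is the sum of $\phi(zy)$ over $z\in\B_w$, with the convention that the stabilizer of $y$ in $R(F)$ has $\delta_R(y)$ elements. For a finite-dimensional group one may take $R=1$, and one obtains $q^{(g-1)\dim U}\sum_{z\in\B_w}\phi(zy)$.

\begin{lemma}\label{unfold}
\begin{enumerate}
\item For levels $R'\subset R$ we have $E_w(\phi,R,y)=\int_{[R]}E_w(\phi,R',uy)\,du$. In particular, $E_w(\phi,y)$ does not depend on the adapted level.
\item Let $h\in H(\A)$ and $\mu=\mu(h)$. Let $\theta$ be a function on the finite set $U(F)R(\A)\backslash U(\A)h$. Then
\[
\int_{[U]}E_w(\phi,R,uh)\theta(uh)\,du=q^{\la\rho,\mu+w\mu\ra+(g-1)\ell(w)}\sum_{y\in U^w(\A)h}\int_{[U_w]}\phi(wuy)\theta(uy)\,du .
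\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\bar R=R/R'$. Then $R'(\A)\backslash R(\A)y=\bar R(\A)/\bar R_y$, where the image $\bar R_y$ of the stabilizer of $y$ is compact open, of volume $\delta_R(y)/\delta_{R'}(y)$. Group the pairs $(z,y')$ according to the class $\bar y$ of $y'$ in $\bar R(F)\backslash\bar R(\A)/\bar R_y$. This gives
\[
E_w(\phi,R,y)=\mathrm{vol}(\bar R_y)\sum_{\bar y}\frac{E_w(\phi,R',\bar y)}{\#\mathrm{Stab}_{\bar R(F)}(\bar y)},
\]
which is the integral in (1). If $R$ is adapted, the integrand is constant by Lemma~\ref{adapted}.

Apply the same computation to the levels $R\subset U$ and to the function $\phi(zy')\theta(y')$. The left side of (2) becomes
\[
q^{\la2\rho,\mu\ra}\sum_{y\in U_w(F)\backslash U(\A)h}\frac{\phi(wy)\theta(y)}{\#\mathrm{Stab}_{U_w(F)}(y)} .
\]
Now use Lemma~\ref{measure}.
\end{proof}

Every point of the finite set in (2) has positive measure. So $E_w(\phi,R,\cdot)$ converges everywhere on $U(\A)h$ as soon as the right side of (2) is finite for $|\phi|$ and $\theta=1$. This way of passing from the constant term to individual points is that of \cite{LLO}.

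Let $J\subset I$ be such that $W_J$ is finite, and let $P_J^-\supset B^-$ be the corresponding parabolic subgroup of $G^0$. Let $\Omega_J$ be the set of longest representatives of the cosets $W_Jw$. The cells $\B_w$ with $w\in\Omega_J$ map bijectively onto the $U(F)$-orbits in $P_J^-(F)\backslash G(F)$.

\begin{lemma}\label{auto}
Let $\phi$ be $P_J^-(F)$-invariant. Suppose that for all $R$ and $y$, the sums $E_w(\phi,R,y)$ with $w\in\Omega_J$ are defined and $\sum_{w\in\Omega_J}|E_w(\phi,R,y)|<\infty$. Then $E=\sum_{w\in\Omega_J}E_w(\phi,\cdot)$ is automorphic on $\YC$.
\end{lemma}

\begin{proof}
Put $E_R=\sum_{w\in\Omega_J}E_w(\phi,R,\cdot)$. Suppose first that $R=U_\Psi$ with $s_i\Psi=\Psi$. Then $P_i(F)$ normalizes $R$ and preserves $\delta_R$, and its orbits on $P_J^-(F)\backslash G(F)$ are unions of at most two cells. Hence $E_R$ is $P_i(F)$-invariant. Such levels are cofinal: take the roots whose coefficients away from $\alpha_i$ have sum at least $m$.

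Call an $F$-subgroup $R'\subset U$ \emph{open} if it contains a level $R$ with $R'/R$ split unipotent. Put $E_{R'}(y)=\int_{[R']}E_R(uy)\,du$. This is independent of $R$ by Lemma~\ref{unfold}(1). Let $\gamma\in P_i(F)$, and let $R'$ lie in the unipotent radical of $P_i$. Choosing $R$ as in the first paragraph, we see that $\gamma R'\gamma^{-1}$ is open and that
\[
E_{\gamma R'\gamma^{-1}}(\gamma y)=E_{R'}(y)\qquad(y\in\Y).
\]
The groups $P_i(F)$ generate $G(F)$, so the same holds for any $\gamma\in G(F)$ once $R'$ is small enough.

Now let $y,\gamma y\in\YC$. Take a small level $R$ adapted to $y$, and put $R'=\gamma R\gamma^{-1}$. Then $E(y)=E_R(y)=E_{R'}(\gamma y)=\int_{[R']}E(u\gamma y)\,du$. Since $R'(\A)\gamma y=R'(F)\gamma y$ and $E$ is $U(F)$-invariant, the integral equals $E(\gamma y)$.
\end{proof}

We turn to the constant terms of $N_{\nu,w}$. Put
\[
Z_\beta=\{y\in U(\A)/U(\OO):\nu(y)=\beta\},\qquad
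Z_\beta^w=\{y\in U^w(\A)/U^w(\OO):\nu(wy)=\beta\}.
\]
The set $Z_\beta$ is the disjoint union of the products $\prod_vZ_{v,\beta_v}$ over all families with $\sum_v\deg(v)\beta_v=\beta$. We call $\beta_v$ the \emph{type} of a point at $v$. Since $wU_ww^{-1}\subset U^-$, Lemma~\ref{unfold}(2) gives
\begin{equation}\label{ct}
\int_{[U]}E_w(\phi_\nu,R,uh)\,du=q^{\la\rho,\mu+w\mu\ra+(g-1)\ell(w)}\,\#Z^w_{\nu-w\mu}.
\end{equation}

\begin{proposition}\label{count}
Assume that $q>\omega$.
\begin{enumerate}
\item The numbers $q^{-2|\beta|}\#Z_\beta$ are bounded, and they tend to $\mathfrak r>0$ as $\beta\to\infty$.
\item Given $i\in I$ and $\epsilon,C>0$, there is a finite set $S$ of places of degree greater than $C$ with the following property. The proportion of points of $Z_\beta$ which have type $\alpha_i^\vee$ at no place of $S$ has a limit less than $\epsilon$ as $\beta\to\infty$.
\item We have $\#Z_\beta^w\le\#Z_\beta$. If $w\ne1$, then $\#Z^w_\beta=o(q^{2|\beta|})$ as $\beta\to\infty$.
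\item We have $\#Z_\beta^w=O(q^{|\beta|+|w^{-1}\beta|})$, uniformly in $w$ and $\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Proposition~\ref{GK},
\[
\sum_\beta q^{-2|\beta|}\#Z_\beta\,z^\beta=\prod_v\G\bigl((q_v^{-1}z_i^{\deg v})_i,\;q_v^{-1}\bigr).
\]
Multiply the factor at $v$ by $\prod_i(1-q_v^{-1}z_i^{\deg v})$. By Lemma~\ref{local}, the new product converges normally on a polydisc of radius greater than $1$. The function $(1-z)\prod_v(1-q_v^{-1}z^{\deg v})^{-1}$ extends holomorphically to $|z|<q$, with value $\kappa$ at $z=1$. So the series equals $\mathcal A(z)\prod_i(1-z_i)^{-1}$, where $\mathcal A$ is holomorphic on a polydisc of radius greater than $1$ and $\mathcal A(1,\dots,1)=\mathfrak r>0$. Its coefficients are the rectangular partial sums of the absolutely convergent series for $\mathcal A(1,\dots,1)$.

(2) Repeat this argument after deleting the term of type $\alpha_i^\vee$ from the factors at $v\in S$. The limiting proportion is
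\[
\prod_{v\in S}\Bigl(1-\frac{q_v-1}{q_v^2\,W(q_v^{-1})}\Bigr).
\]
This can be made arbitrarily small, because $\sum_vq_v^{-1}$ diverges.

(3) The map $y\mapsto wy$ embeds $Z^w_\beta$ in $Z_\beta$, and its image is represented by elements of $wU^ww^{-1}$. If $w\ne1$, choose $i$ with $w^{-1}\alpha_i<0$. The $e_i$-coordinate vanishes on $wU^ww^{-1}$. By \eqref{simple}, a point of the image has type $\alpha_i^\vee$ at no place. Apply (1) and (2).

(4) Let $y\in Z_\beta^w$. Then $y=xh$, where $\mu(h)=w^{-1}\beta$ and $x$ has components in $w^{-1}U^-w$, almost all trivial. For $u\in U_w(\A)$ write $ux=x'u'$, with $x'$ in $U^-\cap w^{-1}U^-w$ and $u'\in U_w(\A)$. The map $u\mapsto u'$ is a translation on a finite-dimensional homogeneous space of the pro-unipotent completion of $w^{-1}U^-w$. It therefore preserves measure, as in the proof of Lemma~\ref{measure}. If $u'\in hU_w(\OO)h^{-1}$, then $\nu(uy)=w^{-1}\beta$. Lemma~\ref{measure} now gives
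\[
\#Z_{w^{-1}\beta}\ge\frac{c_w(h)}{c_w(1)}\,\#Z_\beta^w=q^{|w^{-1}\beta|-|\beta|}\,\#Z_\beta^w ,
\]
and we conclude by (1).
\end{proof}

\section{Equidistribution and the residue}\label{equi}

In this section we prove Theorem~\ref{main}, and we assume its hypotheses.

Fix $m\ge2$. Let $\bar U$ and $\bar{\mathfrak n}$ be the quotients of $U$ and $\mathfrak n\otimes\Fq$ by their parts of height at least $m$. Choose a compact open $\Fq$-subspace $\mathcal C\subset\A$ with $\A=F\oplus\mathcal C$, and identify $\mathcal C$ with $\A/F$. Every $u\in\bar U(\A)$ factors uniquely as $u=\gamma\{u\}$, where $\gamma\in\bar U(F)$ and the coordinates of $\{u\}$ lie in $\mathcal C$. Indeed, by (G1) one solves
\begin{equation}\label{rec}
\gamma_e+\{u\}_e=u_e-p_e(\gamma,\{u\})
\end{equation}
by induction on the height. The Haar measure of $\bar U(\A)$ is the product measure in coordinates. So $u\mapsto\{u\}$ is a measure-preserving homeomorphism from $[\bar U]$ to the compact abelian group $\bar{\mathfrak n}\otimes\A/F$.

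Fix a nontrivial character $\psi$ of $\Fq$. It follows that every locally constant function on $[\bar U]$ of mean zero is a finite linear combination of functions
\[
\Theta_\tau(u)=\psi(\tau\{u\}),
\]
where $\tau$ is a nonzero continuous $\Fq$-linear form on $\bar{\mathfrak n}\otimes\A/F$. The point of the following lemma is its uniformity in $u$.

\begin{lemma}\label{weyl}
Let $\tau\ne0$. There are $d\ge1$, indices $i_1,\dots,i_d\in I$ and a constant $C$ with the following property. If $v_1,\dots,v_d$ are places with
\begin{equation}\label{lac}
\deg v_k> C+m\sum_{j<k}\deg v_j\qquad(1\le k\le d),
\end{equation}
then for every $u\in\bar U(\A)$,
\[
\Bigl|\Avg_{a_k\in\mathfrak p_{v_k}^{-1}/\mathcal O_{v_k}}\Theta_\tau\bigl(u\,x_{i_1}(a_1)\cdots x_{i_d}(a_d)\bigr)\Bigr|\le(d/q_{v_1})^{1/2^d}.
\]
Here $x_{i_k}(a_k)$ is placed at $v_k$.
\end{lemma}

\begin{proof}
\emph{Step 1: choices.} Let $d$ be the largest height in which $\tau$ is nonzero. By (G5) there is a bracket
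\[
\mathbf e=\mathrm{ad}(e_{i_2})\cdots\mathrm{ad}(e_{i_d})\,e_{i_1}
\]
such that $a\mapsto\tau(\mathbf e\otimes a)$ is nonzero on $\A/F$. By Serre duality,
\[
\tau(\mathbf e\otimes a)=\sum_v\mathrm{Tr}_{\mathbb F_{q_v}/\Fq}\mathrm{Res}_v(a\eta)
\]
for a nonzero rational differential $\eta$.

The function $\tau\{\cdot\}$ is locally constant on the compact space $[\bar U]$. Hence it is right invariant under a compact open subgroup $K'=\prod K'_v$, with $K'_v=\bar U(\mathcal O_v)$ outside a finite set $\Sigma$. Enlarge $\Sigma$ so that it contains the zeros and poles of $\eta$. Choose an effective divisor $D_0$ with support $\Sigma$ such that $x_i(a)\in K_v'$ whenever $i\in I$, $v\in\Sigma$ and $\mathrm{ord}_v(a)\ge\mathrm{ord}_v(D_0)$. Put $C=\deg D_0+2g$. Then the $v_k$ are distinct and lie outside $\Sigma$, so the average makes sense.

Let $V_1$ be an $\Fq$-linear complement of $\mathcal O_{v_1}$ in $\mathfrak p_{v_1}^{-1}$. For $k\ge2$, Riemann--Roch and \eqref{lac} show that evaluation at $v_1$ maps
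\[
V_k=H^0\Bigl(X,\mathcal O\bigl(v_k-D_0-m\sum_{1<j<k}v_j\bigr)\Bigr)\subset F
\]
onto $\mathbb F_{q_{v_1}}$. For $b\in V=V_1\times\dots\times V_d$, let $\mathbf x(b)\in\bar U(\A)$ have component $x_{i_k}(b_k)$ at $v_k$ and component $1$ elsewhere. The average in the lemma is unchanged under $a_k\mapsto a_k+b_k$. It is therefore enough to prove the same bound, for every $u$, for
\[
\Avg_{b\in V}\psi(T_u(b)),\qquad T_u(b)=\tau\{u\,\mathbf x(b)\}.
\]

\emph{Step 2: the leading part of $T_u$ does not depend on $u$.} Let $\mathcal S$ be the symmetric algebra of $V^*$ over $\Fq$. Since $\A\otimes\mathcal S=(F\otimes\mathcal S)\oplus(\mathcal C\otimes\mathcal S)$, the recursion \eqref{rec} makes sense in $\bar U(\A\otimes\mathcal S)$. It commutes with evaluation at points of $V$.

Regard $\mathbf x$ as an element of $\bar U(\A\otimes\mathcal S)$. By the homogeneity in (G1), a coordinate of $u\mathbf x$ of height $j$ has degree at most $j$, and its part of degree $j$ does not depend on $u$. By induction with \eqref{rec}, the same is true for both factors of $u\mathbf x$. So $T_u$ is a polynomial of degree at most $d$ whose part of degree $d$ does not depend on $u$.

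For any polynomial $T$ on $V$ of degree at most $d$, the alternating sum
\[
\sum_{\varepsilon\in\{0,1\}^d}(-1)^{d-\sum\varepsilon_k}\,T(b'_1+\varepsilon_1b_1,\dots,b'_d+\varepsilon_db_d)
\]
is the value at $b$ of the part of $T$ which is linear in each $V_k$. In particular, this multilinear part is determined by $T$ as a function. Let $\Lambda$ be the common multilinear part of the $T_u$. Applying the Cauchy--Schwarz inequality once for each $k$, we obtain
\begin{equation}\label{CS}
\Bigl|\Avg_b\psi(T_u(b))\Bigr|^{2^d}\le\Avg_b\psi(\Lambda(b)).
\end{equation}

\emph{Step 3: computation of $\Lambda$.} We may take $u=1$. Put
\[
\gamma=x_{i_d}(b_d)\cdots x_{i_2}(b_2)\in\bar U(F).
\]
We claim that $\gamma^{-1}\mathbf x(b)$ lies in $K_v'$ at every place $v\ne v_1$. If $v$ is none of the $v_j$, this follows from the choice of $D_0$ and of the $V_k$. At $v_j$ with $j\ge2$, the component is
\[
x_{i_2}(-b_2)\cdots x_{i_{j-1}}(-b_{j-1})\cdot\Bigl(x_{i_j}(-b_j)\,x_{i_{j+1}}(-b_{j+1})\cdots x_{i_d}(-b_d)\,x_{i_j}(b_j)\Bigr).
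\]
The factors before the parenthesis are integral. The coordinates of the parenthesis are integral polynomials of degree less than $m$ in $b_j,\dots,b_d$, and each of their monomials involves some $b_k$ with $k>j$. Such a $b_k$ vanishes to order at least $m$ at $v_j$, while $b_j$ has at most a simple pole. This proves the claim.

Since $\gamma$ is integral at $v_1$, it follows that
\[
T_1(b)=\tau\{\mathbf x'(b)\},
\]
where $\mathbf x'(b)$ has component $\gamma^{-1}x_{i_1}(b_1)\gamma$ at $v_1$ and component $1$ elsewhere. As in Step 2, the right side is a polynomial of degree at most $d$, so its multilinear part is $\Lambda$.

Let $\mathcal I\subset\mathcal S$ be the ideal generated by $V_1^*$. The coordinates of $\mathbf x'$ lie in $\A\otimes\mathcal I$. Modulo $\mathcal I^2$ they are the coordinates of the tangent vector $b_1\mathrm{Ad}(\gamma^{-1})e_{i_1}$, placed at $v_1$. The polynomials $p_e$ have no linear terms, so they drop out of \eqref{rec} modulo $\mathcal I^2$. Hence
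\[
\tau\{\mathbf x'\}\equiv\tau\bigl(b_1\mathrm{Ad}(\gamma^{-1})e_{i_1}\bigr)\pmod{\mathcal I^2}.
\]
The multilinear part of $b_1\mathrm{Ad}(\gamma^{-1})e_{i_1}$ is $(-1)^{d-1}b_1\cdots b_d\,\mathbf e$. Therefore
\[
\Lambda(b)=(-1)^{d-1}\,\mathrm{Tr}\bigl(\mathrm{Res}_{v_1}(b_1\eta)\,b_2(v_1)\cdots b_d(v_1)\bigr).
\]
The $d$ factors inside the trace are independent and uniformly distributed in $\mathbb F_{q_{v_1}}$. Averaging over $b_1$ first, we see that the right side of \eqref{CS} is the probability that $b_2(v_1)\cdots b_d(v_1)=0$. This is at most $(d-1)/q_{v_1}$.
\end{proof}

\begin{proposition}\label{equid}
Let $h\in H(\A)$, let $R$ be a level, and let $\theta$ be a function on $U(F)R(\A)\backslash U(\A)h$. Then
\[
\lim_{\beta\to\infty}\Avg_{y\in Z_\beta}\theta(hy)=\int_{[U]}\theta(uh)\,du .
\]
\end{proposition}

\begin{proof}
We may assume that $h_v=1$ for almost all $v$. Choose a representative in $U(F_v)$ for each point of each $Z_{v,\beta_v}$. Take it to be $1$ in type $0$, and of the form $x_i(a)$ in type $\alpha_i^\vee$. This gives a representative $u_y\in U(\A)$ of each $y\in Z_\beta$. For large $m$, the function $u\mapsto\theta(uh)$ is a locally constant function on $[\bar U]$. So it suffices to show that the average of $\Theta_\tau(hu_yh^{-1})$ over $Z_\beta$ tends to $0$ for each $\tau\ne0$.

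Take $d$ and $i_1,\dots,i_d$ from Lemma~\ref{weyl}, and let $\epsilon>0$. Choose finite sets of places $S_1,\dots,S_d$ one after another, where $S_k$ is given by Proposition~\ref{count}(2) for $i_k$ and $\epsilon$. We can arrange that $h_v=1$ and $q_v>1/\epsilon$ on all of them, and that \eqref{lac} holds on $S_1\times\dots\times S_d$. For large $\beta$, all but a proportion $d\epsilon$ of the points of $Z_\beta$ have type $\alpha_{i_k}^\vee$ at some $v_k\in S_k$, for every $k$.

Fix a family of types $(\beta_v)$ with this property, fix such places $v_k$, and fix the components of $y$ at all other places. By \eqref{simple}, the average over the remaining components is the one in Lemma~\ref{weyl}, except that the values $a_k=0$ are omitted. Omitting them changes the average by at most $2d\epsilon$. So the upper limit of the absolute value of the average over $Z_\beta$ is at most $3d\epsilon+(d\epsilon)^{1/2^d}$.
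\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $y\in U(\A)h$ and $\mu=\mu(y)$. Let $\theta$ be the characteristic function of $U(F)y$. By Lemma~\ref{adapted} it is invariant under $R(\A)$ for an adapted level $R$. Hence $\theta_0=\int_{[U]}\theta(uh)\,du$ is positive.

With $\beta=\nu-\mu$, Lemma~\ref{unfold}(2) for $w=1$ gives
\[
q^{-\la2\rho,\nu\ra}N_{\nu,1}(y)=q^{-2|\beta|}\#Z_\beta\cdot\theta_0^{-1}\Avg_{y'\in Z_\beta}\theta(hy').
\]
By Propositions~\ref{count}(1) and \ref{equid}, this is bounded and tends to $\mathfrak r$. For any $w$, formula \eqref{ct} gives
\begin{equation}\label{bound}
N_{\nu,w}(y)\le\theta_0^{-1}q^{\la\rho,\mu+w\mu\ra+(g-1)\ell(w)}\,\#Z^w_{\nu-w\mu}.
\end{equation}
By Proposition~\ref{count}(3), $q^{-\la2\rho,\nu\ra}N_{\nu,w}(y)$ is bounded for fixed $w$, and it tends to $0$ if $w\ne1$. This proves (1).

Choose $\mu_0\in\mu+Q^\vee$ with $\mu_0\le w\mu$ for all $w\in\Omega$, and put $z_i=q^{1-\la\lambda,\alpha_i^\vee\ra}$. Then
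\[
E_\lambda(y)=q^{\la\rho-\lambda,\mu_0\ra}\sum_{\beta\in Q_+^\vee}a_\beta z^\beta ,
\]
where the $a_\beta$ are bounded and tend to $\mathfrak r$ as $\beta\to\infty$. Part (2) follows by Abel summation.

Suppose that $A$ is affine. Then $\mu+Q^\vee\subset\mathfrak C$, and $\xi$ is $W$-invariant with positive coordinates. By \eqref{bound} and Proposition~\ref{count}(4), for $\nu=\nu_0+k\xi$ we have
\[
q^{-\la2\rho,\nu\ra}N_{\nu,w}(y)=O\bigl(q^{(g-1)\ell(w)+\la\rho,w^{-1}\nu_0-\nu_0\ra}\bigr),
\]
uniformly in $w$ and $k$. The right side is summable over $W$. Indeed, we may replace $\nu_0$ by $\nu_0^+$, and $\la\rho,\nu_0^+-w\nu_0^+\ra=\sum_{\alpha\in\Phi_w}\la\alpha,\nu_0^+\ra$ grows faster than any multiple of $\ell(w)$. So the full sum is finite, and its limit is given by dominated convergence. The same estimate applied to \eqref{ct} verifies the hypothesis of Lemma~\ref{auto} with $J=\emptyset$. This proves (3).
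\end{proof}

\section{Cuspidal Eisenstein series}\label{cusp}

In this section we prove Theorem~\ref{fe}. There is no assumption on $p$ or $q$.

Write $\deg_i\alpha$ for the coefficient of $\alpha_i$ in $\alpha$. The ideal $\{\alpha:\deg_i\alpha>0\}$ defines the unipotent radical $U_{(i)}$ of a maximal parabolic subgroup. A \emph{cusp form} is an automorphic function $\varphi$ on $\YC$ such that $\int_{[U_{(i)}]}\varphi(uy)\,du=0$ for all $i$ and $y$.

\begin{lemma}\label{red}
\begin{enumerate}
\item If $\gamma\in B(F)wB(F)$, then $\mu(\gamma y)\le w\mu(y)$. For fixed $y$ and $w$, each value of $\mu(\gamma y)$ is taken on finitely many cosets $B(F)\gamma$.
\item All cusp forms vanish outside a fixed finite set of $G(F)Z(\A)$-orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
We use three standard facts about line subbundles of a rank two bundle on $X$. First, for $\gamma\in B(F)s_iB(F)$ we have $\mu(\gamma y)=s_i\mu(y)-k\alpha_i^\vee$ with $k\ge0$. Second, each $k$ occurs for finitely many cosets $B(F)\gamma$. Third, some $\gamma\in P_i(F)$ satisfies $\la\alpha_i,\mu(\gamma y)\ra\ge-2g$.

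Iterating along a reduced word gives $\mu(\gamma y)=w\mu(y)-\sum_{\alpha\in\Phi_{w^{-1}}}k_\alpha\alpha^\vee$ with $k_\alpha\ge0$. Each family $(k_\alpha)$ occurs for finitely many cosets. This proves (1).

Let $y\in\YC$. If $\la\alpha_i,\mu(y)\ra<-2g$, choose $\gamma$ as in the third fact. Then $\mu(\gamma y)>\mu(y)$, and $\mu(\gamma y)$ lies on the segment from $\mu(y)$ to $s_i\mu(y)$, hence in $\mathfrak C$. By (1), $\mu$ is bounded above by $\mu(y)^+$ on $G(F)y$, so this process stops. We may thus assume that $\mu=\mu(y)$ satisfies $\la\alpha_i,\mu\ra\ge-2g$ for all $i$.

Consider the vectors $(\la\alpha_i,\mu\ra)_i$ of all such $\mu\in\mathfrak C\cap X_*$. By Dickson's lemma, finitely many of them are minimal for the coordinatewise order. So each such $\mu$ is the sum of a dominant coweight and an element of a fixed finite subset of $\mathfrak C$. Hence there is a constant $C$ such that $\la\alpha,\mu\ra\ge\la\alpha_i,\mu\ra-C$ for every root with $\deg_i\alpha>0$. If $\la\alpha_i,\mu\ra>C+2g-2$, then every cusp form vanishes at $y$, by Lemma~\ref{adapted}. This leaves finitely many $\mu$ modulo the cocharacters of $Z$. Each of them is attained on finitely many $B(F)$-orbits.
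\end{proof}

Let $P=MN$ correspond to $J=I\setminus\{o\}$, so that $W_J$ is finite and $N=U_{(o)}$. Let $P^-=MN^-$ be its opposite in $G^0$. Choose $\varpi$ with $\la\varpi,\alpha_i^\vee\ra=\delta_{io}$, and put $\rho_P=\rho-\rho_M$, where $\rho_M$ is half the sum of the positive roots of $M$. For $m\in M(\A)$ and adelic elements $u$ of $N$ and $u^-$ of $N^-$, put
\[
f_s^+(um)=f(m)q^{\la\rho_P-s\varpi,\mu(m)\ra},\qquad f_s^-(u^-m)=f(m)q^{\la-\rho_P-s\varpi,\mu(m)\ra},
\]
and set $f_s^-=0$ outside $\Y^0$. The second function is well defined: if $u^-m\in K_v$, then the Cartan decomposition of $M(F_v)$ and (G4) give $m\in M(\mathcal O_v)$. Define
\[
E^+(f,s)(y)=\sum_{\gamma\in P(F)\backslash G(F)}f_s^+(\gamma y),\qquad E^-(f,s)(y)=\sum_{w\in\Omega_J}E_w(f_s^-,y).
\]

The next lemma is the function field form of the entirety results in \cite{BK,GMP,CLL}.

\begin{lemma}\label{finite}
For $y\in\YC$, the sum defining $E^+(f,s)(y)$ has finitely many nonzero terms.
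\end{lemma}

\begin{proof}
The elements of $Q^\vee$ killed by all $\alpha_j$ with $j\in J$ form a cyclic group. It has a generator $\xi\in Q_+^\vee$ proportional to $\sum_{w\in W_J}w\alpha_o^\vee$. By \cite[Theorem 4.3]{Kac}, $\la\alpha_o,\xi\ra$ is zero in affine type and negative in indefinite type. So $-\xi$ is dominant.

The support of $f$ is compact modulo $M(F)$ and the centre of $M(\A)$ \cite{Ha}. Since $\mu(\gamma y)\in\mu(y)+Q^\vee$, each nonzero term has a representative $\gamma\in B(F)wB(F)$ with $\mu(\gamma y)=\mu_1-k\xi$. Here $k\in\mathbb Z$, and $\mu_1$ lies in a fixed finite subset of $\mu(y)+Q^\vee$. We may assume that $\mu_1\in\mathfrak C$. This is automatic in affine type, and in indefinite type $-\xi\in\mathfrak C$.

By Lemma~\ref{red}(1), $\mu_1-k\xi\le\mu(y)^+$, so $k$ is bounded below. For $k\ge0$, the same lemma applied to $\gamma^{-1}$ gives $\mu(y)\le\mu_1^+-k\xi$, so $k$ is bounded above. For each value of $\mu(\gamma y)$, the inequality $\mu(\gamma y)\le w\mu(y)$ leaves finitely many $w$. Each of these contributes finitely many terms.
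\end{proof}

The following property of the Weyl group is the obstruction discussed in \cite{Sh}.

\begin{lemma}\label{weylgp}
Let $w\in W$ and $i\in I$. If $\deg_i(w^{-1}\alpha_j)=0$ for all $j\in J$, then $i=o$ and $w\in W_J$. Consequently, any $w\in W$ is determined by the roots $w^{-1}\alpha_j$ with $j\in J$.
\end{lemma}

\begin{proof}
The primitive form $\deg_i\circ\,w^{-1}$ on the root lattice equals $\pm\deg_o$. There is a positive imaginary root of full support \cite[Theorem 5.6]{Kac}, and its $W$-translates are positive. So the sign is $+$. Both $\deg_i$ and $\deg_o$ are dominant, so they are equal and $w\in W_J$ \cite[Proposition 3.12]{Kac}. Finally, an element of $W_J$ fixing every $\alpha_j$ with $j\in J$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fe}]
\emph{The local integral.} Let $\G_N$ be the series of Proposition~\ref{GK} with $U$ replaced by $N$. Since $U=U_MN$ and $M(\mathcal O_v)$ normalizes $N$, the Iwasawa decomposition of $M(F_v)$ shows that $\G$ is the product of $\G_N$ and the Gindikin--Karpelevich series of $M$. By \eqref{corr},
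\[
\G_N=\mathfrak m\prod_{\alpha\text{ real},\ \deg_o\alpha>0}\frac{1-tx^{\alpha^\vee}}{1-x^{\alpha^\vee}}=\prod_{\beta,k}(1-t^kx^\beta)^{-m(\beta,k)},
\]
where the last equality defines integers $m(\beta,k)$.

This series is $W_J$-invariant. So every $\beta$ occurring in it satisfies
\begin{equation}\label{cone}
|\beta|\le\sum_{w\in W_J}|w\beta|=C\la\varpi,\beta\ra
\end{equation}
for a constant $C$. It follows that $\sum_{\la\varpi,\beta\ra=j}m(\beta,k)e^\beta$ is the character of a virtual representation $r_{j,k}$ of $M^\vee$, which vanishes for large $k$. At $t=0$, the function $D$ is the Weyl--Kac denominator of the dual algebra. Hence $r_{j,0}=r_j$.

By \eqref{cone} and Lemma~\ref{local}(1), the sum
\begin{equation}\label{major}
\sum_{u\in N(\A)/N(\OO),\ \nu(u)\ne\infty}q^{-\la\mathrm{Re}(s)\varpi+\rho_P,\nu(u)\ra}
\end{equation}
converges for $\mathrm{Re}(s)$ large. Fix such an $s$.

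The points $u\in N(F_v)/N(\mathcal O_v)$ with a given value of $\la\varpi,\nu_v(u)\ra$ form a finite $M(\mathcal O_v)$-stable set. Their $M$-components therefore define a spherical Hecke operator of $M(F_v)$. Normalize the Satake parameter $\sigma_v:X_*\to\mathbb C^\times$ of $f$ so that $f$ has the same eigenvalues as $m\mapsto\sigma_v(\nu_v(m))q_v^{-\la\rho_M,\nu_v(m)\ra}$. Computing the eigenvalues on this function gives
\begin{equation}\label{hecke}
\sum_{u\in N(\A)/N(\OO)}f_s^-(mu)=c(s)f_s^-(m).
\end{equation}
Here $c(s)$ is the product over $v$ of $\G_N$ at $t=q_v^{-1}$ and $x^\beta=\sigma_v(\beta)q_v^{-s\la\varpi,\beta\ra}$. As a power series in $q^{-s}$, it equals $\prod_{j,k}L(js+k,f,r_{j,k})$.

\emph{The cells.} From now on, $w$ denotes the shortest element of its coset $W_Jw$, and $w_J$ is the longest element of $W_J$. Put $E_w^-(R,y)=E_{w_Jw}(f_s^-,R,y)$. The function $f$ is bounded, and $wU^{w_Jw}w^{-1}\subset N$. So $E^-_w(R,y)$ converges absolutely, by Lemma~\ref{unfold}(2) and \eqref{major}. Up to a positive constant, its integral against $\theta$ as in that lemma is
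\begin{equation}\label{minus}
\sum_{y\in U^{w_Jw}(\A)h}\int_{[U_{w_Jw}]}f_s^-(wuy)\theta(uy)\,du .
\end{equation}
Let $E_w^+$ be the part of $E^+(f,s)$ coming from $P(F)wU(F)$. For $\mu(h)\in\mathfrak C$, its integral against $\theta$ unfolds to
\begin{equation}\label{plus}
\int_{U^w(\A)\backslash U(\A)}\int_{[U^w]}f_s^+(wuu'h)\theta(uu'h)\,du\,du' .
\end{equation}
This converges absolutely, by Lemma~\ref{finite} and the finiteness of $U(F)\backslash U(\A)h$.

Let $R=U_\Psi$, and suppose that $w^{-1}\alpha_j\in\Psi$ for some $j\in J$. In \eqref{minus} and \eqref{plus}, integrate first over the normal subgroups $U_{w_Jw}\cap R$ and $U^w\cap R$, under which $\theta$ is invariant. After conjugation by $w$, both project onto the subgroup of $U_M$ whose roots $\alpha$ satisfy $w^{-1}\alpha\in\Psi$. These roots form an ideal containing $\alpha_j$. So the subgroup contains the unipotent radical of a proper parabolic subgroup of $M$, and both integrals vanish by cuspidality. As $\theta$ is arbitrary, $E_w^-(R,\cdot)$ and the average of $E_w^+$ over $[R]$ are zero.

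By Lemma~\ref{weylgp}, for a given level this applies to all but finitely many $w$. Thus $E^-(f,s)$ is a finite sum of cells at each point, and it is automorphic by Lemma~\ref{auto}.

\emph{The constant terms.} The constant term along $U_{(i)}$ at $y\in\YC$ is the average over $[R]$, where $R$ is the product of $U_{(i)}$ and a small adapted level. By the vanishing just proved and Lemma~\ref{weylgp}, the constant terms of $E_w^\pm$ vanish unless $i=o$ and $w=1$. In that case $E_1^+=f_s^+$. The group $N(F)$ acts simply transitively on $\B_{w_J}$, so \eqref{hecke} gives
\[
E_1^-(N,m)=\delta_N(m)\,c(s)f_s^-(m)=q^{(g-1)\dim U_M}c(s)f_s^+(m).
\]
Therefore $\varphi_s=E^-(f,s)-q^{(g-1)\dim U_M}c(s)E^+(f,s)$ is a cusp form. The last assertion of the theorem is Lemma~\ref{red}(2).
\end{proof}

We end by showing which $L$-functions occur, and that the cuspidal term is really present.

\begin{proposition}\label{examples}
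Let $M_0$ be a split reductive group with nontrivial simply connected derived group. Let $r$ be an irreducible representation of $M_0^\vee$ which is nontrivial on each simple factor. Then there are $G$ and $P$ as above such that $M=M_0\times\mathbb G_m^2$ and $r_1$ restricts to $r$. If $M_0$ is a general linear group and $g\ge2$, then for this $G$ and every $f\ne0$, the family $\varphi_s$ is not identically zero.
\end{proposition}

\begin{proof}
Let $\beta$ be the lowest weight of $r$, and put $\beta^*=\sum_\alpha\la\alpha,\beta\ra\alpha$, where $\alpha$ runs over all roots of $M_0$. Then $\la\beta^*,\alpha_j^\vee\ra=b_j\la\alpha_j,\beta\ra\le0$, with $b_j=\frac12\sum_\alpha\la\alpha,\alpha_j^\vee\ra^2\ge4$. Adjoin to the root datum of $M$ the simple coroot and root
\[
\alpha_o^\vee=(\beta,1,0),\qquad\alpha_o=(\beta^*,\,2-\la\beta^*,\beta\ra,\,1).
\]
The resulting generalized Cartan matrix is indecomposable, and it is symmetrized by the $b_j$ together with $b_o=1$. It is not of finite type, because $a_{oj}a_{jo}\ge4$ for some $j$. The representation $r_1$ is irreducible with lowest weight $\alpha_o^\vee$.

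Now let $M_0$ be a general linear group and $g\ge2$. Let $\chi_0$ be a nontrivial character of $\A/F$, and put $\chi(u)=\chi_0(\sum_iu_{e_i})$. The simple roots are part of a basis of the character lattice. So there is $h\in H(\A)$ such that each $\alpha_i(h)\OO$ is the conductor of $\chi_0$. Then $\la\alpha_i,\mu(h)\ra=2g-2>0$, so that $h\in\YC$, and we may take $\theta(uh)=\chi(u)$.

For each $w$ there is an $i$ with $\deg_o(w\alpha_i)>0$, since $w^{-1}$ sends a positive imaginary root of full support to a positive root. So \eqref{plus} vanishes for every $w$. If $w\ne1$ is shortest in $W_Jw$, then some $w\alpha_i$ is a root of $N^-$, so \eqref{minus} vanishes. For $w=1$, the sum \eqref{minus} is a nonzero exponential factor times a power series in $q^{-s}$ with constant term
\[
\int_{[U_M]}f(uh)\chi(u)\,du .
\]
This is the first Whittaker coefficient of a cuspidal eigenform on a general linear group, which is nonzero. Hence the $\chi$-coefficient of $\varphi_s$ at $h$ is not identically zero.
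\end{proof}

\begin{thebibliography}{CGLLM}

\bibitem[BGR]{BGR} N. Bardy-Panse, S. Gaussent and G. Rousseau, \emph{Macdonald's formula for Kac--Moody groups over local fields}, Proc. London Math. Soc. \textbf{119} (2019).

\bibitem[BFK]{BFK} A. Braverman, M. Finkelberg and D. Kazhdan, \emph{Affine Gindikin--Karpelevich formula via Uhlenbeck spaces}, in: Contributions in analytic and algebraic number theory, Springer, 2012.

\bibitem[BGKP]{BGKP} A. Braverman, H. Garland, D. Kazhdan and M. Patnaik, \emph{An affine Gindikin--Karpelevich formula}, Contemp. Math. \textbf{610} (2014).

\bibitem[BK]{BK} A. Braverman and D. Kazhdan, \emph{Representations of affine Kac--Moody groups over local and global fields: a survey of some recent results}, arXiv:1205.0870.

\bibitem[CGLLM]{CGLLM} L. Carbone, H. Garland, K.-H. Lee, D. Liu and S. D. Miller, \emph{On the convergence of Kac--Moody Eisenstein series}, arXiv:2005.13636.

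\bibitem[CLL]{CLL} L. Carbone, K.-H. Lee and D. Liu, \emph{Entirety of certain cuspidal Eisenstein series on Kac--Moody groups}, Algebra Number Theory \textbf{16} (2022).

\bibitem[FMT]{FMT} J. Franke, Yu. I. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. \textbf{95} (1989).

\bibitem[G]{G} H. Garland, \emph{Absolute convergence of Eisenstein series on loop groups}, Duke Math. J. \textbf{135} (2006).

\bibitem[GMP]{GMP} H. Garland, S. D. Miller and M. Patnaik, \emph{Entirety of cuspidal Eisenstein series on loop groups}, Amer. J. Math. \textbf{139} (2017).

\bibitem[GW]{GW} W. T. Gowers and J. Wolf, \emph{Linear forms and higher-degree uniformity for functions on $\mathbb F_p^n$}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[Ha]{Ha} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. \textbf{100} (1974).

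\bibitem[He]{He} A. H\'ebert, \emph{Gindikin--Karpelevich finiteness for Kac--Moody groups over local fields}, Int. Math. Res. Not. (2017).

\bibitem[Kac]{Kac} V. G. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[Kap]{Kap} M. Kapranov, \emph{The elliptic curve in the S-duality theory and Eisenstein series for Kac--Moody groups}, arXiv:math/0001005.

\bibitem[Kat]{Kat} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. \textbf{47} (1986).

\bibitem[La1]{La1} R. P. Langlands, \emph{The volume of the fundamental domain for some arithmetical subgroups of Chevalley groups}, Proc. Sympos. Pure Math. \textbf{9} (1966).

\bibitem[La2]{La2} R. P. Langlands, \emph{Euler products}, Yale University Press, 1971.

\bibitem[LLO]{LLO} K.-H. Lee, D. Liu and T. Oliver, \emph{Convergence of Kac--Moody Eisenstein series over a function field}, arXiv:2203.08628.

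\bibitem[LL]{LL} K.-H. Lee and P. Lombardo, \emph{Eisenstein series on affine Kac--Moody groups over function fields}, Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem[Liu]{Liu} D. Liu, \emph{Eisenstein series on loop groups}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem[Ma1]{Ma1} T. Marquis, \emph{An introduction to Kac--Moody groups over fields}, European Mathematical Society, 2018.

\bibitem[Ma2]{Ma2} T. Marquis, \emph{Around the Lie correspondence for complete Kac--Moody groups and Gabber--Kac simplicity}, arXiv:1509.01976.

\bibitem[MPW]{MPW} D. Muthiah, A. Pusk\'as and I. Whitehead, \emph{Correction factors for Kac--Moody groups and $t$-deformed root multiplicities}, arXiv:1806.05209.

\bibitem[Pe]{Pe} E. Peyre, \emph{Points de hauteur born\'ee sur les vari\'et\'es de drapeaux en caract\'eristique finie}, Acta Arith. \textbf{152} (2012).

\bibitem[Ro]{Ro} G. Rousseau, \emph{Groupes de Kac--Moody d\'eploy\'es sur un corps local, II. Masures ordonn\'ees}, Bull. Soc. Math. France \textbf{144} (2016); English version, arXiv:2508.08728.

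\bibitem[Sh]{Sh} F. Shahidi, \emph{Infinite dimensional groups and automorphic $L$-functions}, Pure Appl. Math. Q. \textbf{1} (2005).

\bibitem[Te]{Te} T. Terragni, \emph{On the growth of a Coxeter group}, Groups Geom. Dyn. \textbf{10} (2016).

\end{thebibliography}

\end{document}
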